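\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{Tr}
\newcommand{\vr}{\varrho}
\newcommand{\J}{\mathbf J}
\newcommand{\w}{\mathbf w}
\newcommand{\E}{\mathcal E}
\newcommand{\Fi}{\mathcal I}
\newcommand{\U}{\mathcal U}
\newcommand{\B}{\mathcal B}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\Hb}{\mathcal H}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathbb M}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathbb I}
\newcommand{\R}{\mathfrak R}
\allowdisplaybreaks

\title{On energy conserving weak solutions of the quantum Euler system\\ for arbitrary finite energy data}
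\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the quantum Euler system with pressure $a\vr^\gamma$ on a torus or in a box. Its known global solutions for general data are dissipative solutions, which carry a Reynolds stress. We show that every finite energy datum, with vacuum and vorticity allowed, admits a global weak solution with no Reynolds stress. Its energy never exceeds the initial energy and equals it at all but finitely many times. This holds for all $\gamma>1$ in two dimensions and for $1<\gamma\le2$ in three. For the other exponents it holds up to an arbitrarily small initial jump of the energy. If $\gamma\le1+2/d$, the result includes the isentropic Euler system, and weak solutions are dense among the dissipative solutions with the same data.
\end{abstract}

\section{Introduction}

Superfluids and Bose--Einstein condensates are often described by the Euler equations with an additional force due to the Bohm potential. If the initial state comes from a wave function, one can solve a Schr\"odinger equation instead. A state with distributed vorticity has no wave function, and the hydrodynamic system must then be solved directly.

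\subsection{The system}

Let $\Omega$ be a flat rectangular torus of dimension $d\ge2$. The density $\vr$ and the momentum $\J$ satisfy
\begin{equation}\label{QE}
\partial_t\vr+\dv\J=0,\qquad
\partial_t\J+\dv\frac{\J\otimes\J}{\vr}+\nabla p(\vr)=\frac\hbar2\,\vr\nabla\frac{\Delta\sqrt\vr}{\sqrt\vr},
\end{equation}
where $p(\vr)=a\vr^\gamma$, $a>0$, $\gamma>1$. We allow $\hbar=0$, in which case all terms containing $\hbar$ are omitted. For $U=[\vr,\J]$ put
\[
\F_0(U)=\frac{\J\otimes\J}{\vr}+\frac\hbar4\frac{\nabla\vr\otimes\nabla\vr}{\vr},\qquad \F(U)=\F_0(U)+p(\vr)\I .
\]
Then \eqref{QE} is the linear system
\begin{equation}\label{L}
\partial_t\vr+\dv\J=0,\qquad \partial_t\J+\dv\T=\frac\hbar4\nabla\Delta\vr
\end{equation}
together with the constraint $\T=\F(U)$. With $P=p/(\gamma-1)$, the energy is
\[
\E(U)=\int_\Omega\frac{|\J|^2}{2\vr}+\int_\Omega P(\vr)+\frac\hbar8\Fi(\vr),\qquad
\Fi(\vr)=\int_\Omega\frac{|\nabla\vr|^2}{\vr}=4\|\nabla\sqrt\vr\|_2^2 .
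\]

\subsection{State of the art}

Antonelli and Marcati \cite{AM} constructed finite energy weak solutions for data given by a wave function; see also \cite{AMZ,Yu}. Audiard and Haspot \cite{AH} treated small irrotational data. Donatelli, Feireisl and Marcati \cite{DFM} obtained weak solutions by convex integration when $\sqrt{\vr_0}\in C^2$, $\vr_0>0$ a.e.\ and the initial velocity is $C^3$. The energy of these solutions may jump up at $t=0$, and they get the energy inequality only for specially constructed data. For general data, dissipative solutions were obtained by Bresch, Gisclon and Lacroix-Violet \cite{BGL} and, in a formulation with a Reynolds stress, by Basari\'c and Tang \cite[Theorem 4.2]{BT}. The latter paper records the existence of weak solutions for large data as an open problem.

For $\hbar=0$ and $\gamma\le1+2/d$, Chen, Vasseur and Yu \cite{CVY} found weak solutions with the total energy inequality for a dense set of data. Boutros and Markfelder \cite{BM} obtained a dense set of data with the local energy inequality. For the incompressible Euler equations the result for dense data is due to Sz\'ekelyhidi and Wiedemann \cite{SW}, and the total energy inequality was very recently achieved for every $L^2$ datum \cite{Inc}.

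\subsection{Structure of the paper}

Section 2 introduces the notions of solution. In Section 3 we prove existence of energy conserving weak solutions (Theorem \ref{main}) and their density among dissipative solutions (Theorem \ref{dense}). In a box we obtain the boundary conditions of \cite{BT} (Corollary \ref{box}). The Appendix contains three estimates on densities.

Two tools come from earlier work. The first is to restart a dissipative solution and discard its energy defect \cite{BFH,FJL}. The second is to turn a positive definite Reynolds stress into oscillations of the momentum \cite{DS,DFM,CVY}; we prove the version that we need. Convex combinations of subsolutions were used in \cite{CVY}. Our result for $\gamma\le1+2/d$ is the compressible analogue of \cite{Inc}. We have not compared the proofs, and claim no priority for the convexity argument of Section \ref{sb}.

For $\gamma>1+2/d$, converting a pressure defect into kinetic energy increases the total energy. This is the source of the restriction in \cite{CVY}. The main work, in Section \ref{sc}, is to overcome it by means of the quantum term. The range that we reach includes the Gross--Pitaevskii exponent $\gamma=2$ in three dimensions.

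We do not settle the case $d=3$, $\gamma>2$, where we need an arbitrarily small excess of energy. Nor do we treat the curved domains or the viscous system of \cite{BT}. Our energy statements concern the total energy only.

\section{Dissipative and weak solutions}

A \emph{state} is a pair $U=[\vr,\J]$ with $\vr\ge0$, mass $m=\int_\Omega\vr>0$ and $\E(U)<\infty$. At $\vr=0$, a quotient $|z|^2/\vr$ means $0$ if $z=0$ and $\infty$ otherwise. We write $f_s=e^{s\Delta}f$ for the heat flow when $s$ or $\beta$ is the subscript. We denote by $\|\cdot\|_*$ the norm of $W^{-k,2}(\Omega)$ for a fixed $k>d/2+1$.

The functions $p$ and $\F_0:(\xi\otimes\xi)$ are convex and lower semicontinuous in $(\vr,\J,\nabla\vr)$. Hence each of the three terms of $\E$ is convex, lower semicontinuous under convergence in distributions, and non-increasing under the heat flow.

\begin{definition}[Subsolution]
A \emph{subsolution} on a closed time interval is a triple $\U=[U,\M,q]$ with the following properties.
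\begin{itemize}
\item[(i)] $U(t)$ is a state for every $t$ and is continuous in $t$ in the sense of distributions. Both $\M$ and $q$ are bounded, weakly-$*$ measurable functions of $t$. Their values are symmetric matrix valued measures and scalar measures on $\Omega$, respectively.
\item[(ii)] System \eqref{L} holds in distributions with $\T=\M+q\I$.
\item[(iii)] $\M\ge\F_0(U)$ and $q\ge p(\vr)$ for a.e.\ $t$.
\end{itemize}
Its \emph{Reynolds stress} is $\R=\T-\F(U)\ge0$. It is \emph{pressure exact} if $q=p(\vr)$, and a \emph{weak solution} if $\R=0$.
\end{definition}

The \emph{total energy} and the \emph{pressure defect} of $\U$ are
\[
E[\U]=\int_\Omega\Big(\frac12\tr\M+\frac q{\gamma-1}\Big),\qquad \Pi[\U]=\int_\Omega\Big(\frac q{\gamma-1}-P(\vr)\Big).
\]
They satisfy $0\le\Pi\le E-\E(U)$, and $E=\E(U)$ a.e.\ forces $\R=0$. We call $\U$ a \emph{dissipative solution with energy bound $E_0$} if $E[\U]\le E_0$ a.e. Then $\E(U(t))\le E_0$ for every $t$, since $t\mapsto\E(U(t))$ is lower semicontinuous.

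Converting $\R$ into kinetic energy will produce the energy
\begin{equation}\label{real}
\widetilde E[\U]:=\E(U)+\frac12\int_\Omega\tr\R=E[\U]+c_\gamma\Pi[\U],\qquad c_\gamma=\frac d2(\gamma-1)-1 .
\end{equation}
Countable convex combinations of subsolutions with uniformly bounded total energies are subsolutions. So are concatenations of subsolutions whose states agree at the junction.

The following is a periodic version of \cite[Theorem 4.2]{BT}.

\begin{lemma}\label{diss}
Every state $U_0$ is the initial value of a subsolution on $[0,\infty)$ with $E\le\E(U_0)$. It can be chosen pressure exact if $\hbar>0$ and either $d=2$, or $d=3$ and $\gamma<3$.
\end{lemma}

\begin{proof}
Let $X_n$ be the space of trigonometric vector fields of degree at most $n$, with orthogonal projection $\mathsf P_n$. Put $[\vr^n_0,\J^n_0]=e^{\Delta/n}U_0$. We seek $\mathbf u(t)\in X_n$ and $U=[\vr,\vr\mathbf u]$ with
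\[
\partial_t\vr+\dv(\vr\mathbf u)=0,\qquad
\mathsf P_n\Big(\partial_t(\vr\mathbf u)+\dv\F(U)-\frac\hbar4\nabla\Delta\vr\Big)=0 .
\]
Here $\vr(0)=\vr_0^n$, and $\mathbf u(0)$ is the projection of $\J_0^n/\vr_0^n$ onto $X_n$ in $L^2(\vr_0^n\,dx)$. For given $\mathbf u$, the first equation has a smooth positive solution, which is locally Lipschitz in $\mathbf u$ in every $C^k$ norm. The contraction principle gives a unique local solution. Testing with $\mathbf u$ shows that the energy is constant, hence at most $\E(U_0)$.

A nonzero element of $X_n$ is nonzero a.e. By compactness, $\int\vr|\mathbf v|^2\ge c_n\|\mathbf v\|_2^2$ for all $\mathbf v\in X_n$ and all $\vr\ge0$ of mass $m$ in a given ball of $L^\gamma$. Thus $\mathbf u$ stays bounded and the solution $U^n$ is global.

Each Fourier coefficient of $U^n$ is Lipschitz in $t$, uniformly for large $n$. Along a subsequence, $U^n(t)\to U(t)$ weakly for every $t$, while $\F_0(U^n)\to\M$ and $p(\vr^n)\to q$ weakly-$*$. The limit satisfies (i), (ii) and the energy bound, and (iii) follows from convexity. Under the last hypothesis, $\sqrt{\vr^n(t)}$ is bounded in $H^1$, which embeds compactly in $L^{2\gamma}$. Hence $q=p(\vr)$.
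\end{proof}

To \emph{restart} $\U$ at time $\tau$ means to keep it up to $\tau$ and to continue from $U(\tau)$ by Lemma \ref{diss}. The total energy after $\tau$ is then at most $\E(U(\tau))$.

\section{Existence}

\begin{theorem}[Existence of energy conserving weak solutions]\label{main}
Let $U_0$ be any state and let $E_0\ge\E(U_0)$. Assume one of the following:
\begin{itemize}
\item[(a)] $E_0>\E(U_0)$;
\item[(b)] $\gamma\le1+2/d$;
\item[(c)] $\hbar>0$, and either $d=2$, or $d=3$ and $\gamma\le2$.
\end{itemize}
Then \eqref{QE} has a weak solution on $[0,\infty)$ with $U(0)=U_0$ such that $\E(U(t))\le E_0$ for every $t$, with equality for all but finitely many $t$.
\end{theorem}

In cases (b) and (c) one may thus take $E_0=\E(U_0)$.

\begin{theorem}[Density of weak solutions]\label{dense}
Let $\gamma\le1+2/d$, and let $B$ be the state of a dissipative solution on $[0,\infty)$ with datum $U_0$ and energy bound $E_0$. For all $T,\varepsilon>0$ there is a weak solution $U$ as in Theorem \ref{main} with $\sup_{t\le T}\|U(t)-B(t)\|_*\le\varepsilon$. Moreover, either $B$ is the only such dissipative solution, or there are infinitely many such weak solutions.
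\end{theorem}

\begin{corollary}[Existence in a box]\label{box}
Theorem \ref{main} holds in $Q=\prod_i(0,L_i)$ with the boundary conditions $\nabla\vr\cdot\mathbf n=0$, $\J\cdot\mathbf n=0$, in the following sense. For all $\tau>0$,
\begin{align*}
\Big[\int_Q\vr\phi\Big]_0^\tau&=\int_0^\tau\!\!\int_Q\big(\vr\,\partial_t\phi+\J\cdot\nabla\phi\big),\\
\Big[\int_Q\J\cdot\varphi\Big]_0^\tau&=\int_0^\tau\!\!\int_Q\Big(\J\cdot\partial_t\varphi+\F(U):\nabla\varphi+\frac\hbar4\nabla\vr\cdot\nabla\dv\varphi\Big),
\end{align*}
whenever $\phi\in C^1([0,\tau]\times\overline Q)$, $\varphi\in C^1([0,\tau];C^2(\overline Q;\mathbb R^d))$ and $\varphi\cdot\mathbf n=0$ on $\partial Q$.
\end{corollary}

These are the identities of \cite[Definition 2.2]{BT} with $\R=0$.

\subsection{Gaussian averaging}

A \emph{profile} is a function
\[
b(t)=\frac12\sum_j\sigma_j(t-s_j)_+^2,\qquad \sigma_j\ge0,\quad \sum_j\sigma_j<\infty,
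\]
where no $s_j$ precedes the initial time. We set $b''(t)=\sum_{s_j<t}\sigma_j$. By the Cauchy--Schwarz inequality, $(b')^2\le2bb''$. For a subsolution $\U$, define $\Hb_b\U=[U^b,\M^b,q^b]$ by
\begin{gather*}
\vr^b=e^{b\Delta}\vr,\qquad \J^b=e^{b\Delta}(\J-b'\nabla\vr),\qquad q^b=e^{b\Delta}q,\\
\M^b=e^{b\Delta}\big(\M-b'(\nabla\J+\nabla\J^\top)+(b')^2\nabla^2\vr+b''\vr\,\I\big).
\end{gather*}
The operator $\Hb_b$ is linear, satisfies $\Hb_b\Hb_{\tilde b}=\Hb_{b+\tilde b}$, and is the identity at times when $b=0$.

\begin{lemma}\label{avg}
$\Hb_b\U$ is a subsolution, and
\begin{equation}\label{avgE}
E[\Hb_b\U]=E[\U]+\frac{dm}2b'',\qquad \Pi[\Hb_b\U]=\Pi[\U]+\int_\Omega\big(P(\vr)-P(\vr^b)\big).
\end{equation}
At every time,
\begin{equation}\label{avgI}
\E(U^b)\le\E(U)+\frac{dm}2b''-\frac\hbar8\big(\Fi(\vr)-\Fi(\vr^b)\big).
\end{equation}
\end{lemma}

\begin{proof}
System \eqref{L} follows by differentiating each Fourier coefficient, and \eqref{avgE} by integrating over $\Omega$. Fix $t$ with $b>0$. Let $X$ be a centred Gaussian vector of covariance $2b\I$, let $Y=b'X/(2b)$, and write $\langle\cdot\rangle$ for expectation. Gaussian integration by parts gives
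\begin{align*}
U^b&=\big\langle[\vr,\J+\vr Y](\cdot-X)\big\rangle,\\
\M^b&=\big\langle(\M+\J\otimes Y+Y\otimes\J+\vr\,Y\otimes Y)(\cdot-X)\big\rangle+\Big(b''-\frac{(b')^2}{2b}\Big)\vr^b\,\I .
\end{align*}
The last term is non-negative, and the expression being averaged dominates $\F_0(\vr,\J+\vr Y)(\cdot-X)$. Jensen's inequality gives $\M^b\ge\F_0(U^b)$ and $q^b\ge p(\vr^b)$. Applied to the kinetic and internal energies, it also gives \eqref{avgI}, because $\langle Y\rangle=0$ and $\langle|Y|^2\rangle\le d\,b''$.
\end{proof}

We call a subsolution \emph{regular} on an open interval $I$ if $\vr>0$, $U\in C(I;C^k)$ and $\T\in L^\infty_{\rm loc}(I;C^k)$ for every $k$. Thus $\Hb_b\U$ is regular wherever $b>0$.

\begin{lemma}\label{smooth}
Let $\U$ be a subsolution on an interval with left endpoint $t_*$. Suppose $\widetilde E[\U]\le E_0-\mu(t)$ a.e., where $\mu$ is non-decreasing and positive for $t>t_*$. If $c_\gamma>0$, assume also that the interval is bounded and that the densities $\vr(t)$ form a precompact set in $L^\gamma$. Then there are profiles $b$, positive for $t>t_*$ and with $\sum\sigma_j$ arbitrarily small, such that $\widetilde E[\Hb_b\U]\le E_0-\mu/2$ a.e.
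\end{lemma}

\begin{proof}
By \eqref{real} and \eqref{avgE}, $\widetilde E$ increases by at most $\frac{dm}2b''+\omega(b)$. Here $\omega=0$ if $c_\gamma\le0$. Otherwise precompactness allows a non-decreasing $\omega$ with $\omega(0+)=0$. Take $s_j\downarrow t_*$ and $\sigma_j>0$. Choose the tails $\sum_{i\ge j}\sigma_i$ so small that the increase is at most $\mu(s_j)/2$ for $s_j<t\le s_{j-1}$, where $s_0$ is the right endpoint.
\end{proof}

\subsection{Removal of the Reynolds stress}

\begin{proposition}\label{CI}
Let $\U$ be a subsolution on $\overline I$, regular on the open interval $I$. Assume $\operatorname{ess\,sup}_K\widetilde E[\U]<E_0$ for every compact $K\subset I$, and let $\varepsilon>0$. Then there are infinitely many weak solutions $U'$ on $\overline I$ such that $U'=U$ at the finite endpoints of $I$, and
\[
\E(U'(t))=E_0,\qquad \|U'(t)-U(t)\|_*\le\varepsilon\qquad\text{for every }t\in I.
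\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first make the stress continuous and positive definite. Choose a continuous $\mu>0$ on $I$ with $\widetilde E\le E_0-\mu$ a.e., and a locally finite smooth partition of unity $\zeta_i(t)$ with compact supports in $I$. Let $\eta_\epsilon$ be an even mollifier in time, and let $\omega_\epsilon$ be the compactly supported solution of $\omega_\epsilon''=\eta_\epsilon-\delta_0$. Then $\|\omega_\epsilon\|_{W^{1,1}}\to0$ as $\epsilon\to0$. Put $\mathbb W=\sum_i\omega_{\epsilon_i}*(\zeta_i\T)$ and
\[
\hat\vr=\vr+\dv\dv\mathbb W,\quad \hat\J=\J-\dv\partial_t\mathbb W,\quad
\hat\T=\sum_i\eta_{\epsilon_i}*(\zeta_i\T)+\frac\hbar4(\Delta\dv\dv\mathbb W)\,\I .
\]
These fields are continuous. They solve \eqref{L}, because the sum in $\hat\T$ equals $\T+\partial_t^2\mathbb W$.

Call an error \emph{small} if the choice of the $\epsilon_i$ can bound it by any prescribed positive continuous function of $t$. The fields $\mathbb W$, $\partial_t\mathbb W$ and their spatial derivatives up to order four are small. In particular we may assume $\hat\vr>0$. Since $\F(U)$, $\E(U)$ and $\mu$ are continuous, the inequalities
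\[
\T\ge\F(U),\qquad \E(U)+\frac12\int_\Omega\tr(\T-\F(U))\le E_0-\mu
\]
hold for $[\hat U,\hat\T]$ up to small errors. Add to $\hat\T$ the multiple $c(t)\I$ that raises the left side of the second inequality to $E_0$. Then $c\ge\mu/(d|\Omega|)$, which absorbs the error in the first inequality.

From now on the density is $\hat\vr$, and we write it as $\vr$. Call $[\J,\R]$ \emph{strict} if it is continuous on $I\times\Omega$, solves \eqref{L} with $\T=\F(U)+\R$, and satisfies
\begin{equation}\label{strict}
\R>0,\qquad \E(U(t))+\tfrac12R(t)=E_0\quad(t\in I),\qquad\text{where } R(t)=\int_\Omega\tr\R .
\end{equation}
We have just constructed a strict pair.

\textbf{Step 2.} We claim that there is $\kappa=\kappa(d)>0$ with the following property. Let $[\J,\R]$ be strict, and let $K\Subset K'\subset I$ be compact intervals. Then there is a strict pair $[\J+\w,\R']$, unchanged for $t\notin K'$, with $\sup_t\|\w\|_*$ arbitrarily small and
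\begin{equation}\label{gain}
R'(t)\le(1-\kappa)R(t),\qquad \int_\Omega\frac{|\w|^2}{\vr}\le R(t)\qquad(t\in K).
\end{equation}

Take finitely many smooth cutoffs $\chi_1,\chi_2,\dots$ with supports of small diameter in $K'\times\Omega$. We require $\sum\chi_j^2\le1$, with equality on $K\times\Omega$, and that at most $n_d=2^{d+1}$ supports meet at any point. Let $\vr_j,\mathbf u_j,\R_j$ be the values of $\vr,\J/\vr,\R$ at a point of the $j$-th support. Let $\lambda_j$ be the largest eigenvalue of $\R_j$, with unit eigenvector $\mathbf e_j$. Choose $\xi_j\perp\mathbf e_j$ with $|\xi_j|=j$. In local coordinates, and for a large parameter $\ell$, set
\begin{gather*}
\mathbf a_j=\Big(\frac{\vr_j\lambda_j}{2n_d}\Big)^{1/2}\mathbf e_j,\qquad \theta_j=\ell\,\xi_j\cdot(x-t\mathbf u_j),\\
\w=\sum_j\frac{\dv\big(\chi_j\sin\theta_j\,(\mathbf a_j\otimes\xi_j-\xi_j\otimes\mathbf a_j)\big)}{\ell|\xi_j|^2}
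=\sum_j\chi_j\mathbf a_j\cos\theta_j+O(1/\ell),\\
\mathbb V=\sum_j\chi_j\cos\theta_j\,(\mathbf u_j\otimes\mathbf a_j+\mathbf a_j\otimes\mathbf u_j).
\end{gather*}
Then $\dv\w=0$. In $\mathbf f=\partial_t\w+\dv\mathbb V$ the terms of order $\ell$ cancel. Thus $\mathbf f$ is bounded, has mean zero, and tends weakly to zero in $x$ as $\ell\to\infty$, uniformly in $t$. With $\mathbf v=\Delta^{-1}\mathbf f$, the tensor $\mathbb A=\nabla\mathbf v+\nabla\mathbf v^\top-(\dv\mathbf v)\I$ satisfies $\dv\mathbb A=\mathbf f$ and tends to zero uniformly. Define
\[
\R'=\R+\mathbb V-\mathbb A+c(t)\I-\frac{\J\otimes\w+\w\otimes\J+\w\otimes\w}{\vr},
\]
where $c(t)$ is determined by $\int_\Omega\tr(\mathbb V-\mathbb A+c\I)=0$. Then \eqref{L} and the identity in \eqref{strict} are preserved, and $c\to0$ uniformly.

The Cauchy--Schwarz inequality gives $\w\otimes\w\le\frac12\sum\chi_j^2\vr_j\R_j+O(1/\ell)$. Also, $\mathbb V$ cancels the terms linear in $\w$, up to the oscillation of $\J/\vr$ on the supports and $O(1/\ell)$. Hence $\R'\ge\R/4$ if first the supports are small enough and then $\ell$ is large enough.

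Since $\xi_i\ne\pm\xi_j$ for $i\ne j$, both $R-R'$ and $\int|\w|^2/\vr$ converge, uniformly in $t$, to
\[
\frac12\sum_j\int_\Omega\frac{\chi_j^2|\mathbf a_j|^2}{\vr}.
\]
For small supports and $t\in K$, this is as close as we wish to $(4n_d)^{-1}\int\lambda_{\max}(\R)$. The latter lies between $R/(4dn_d)$ and $R/(4n_d)$. This proves \eqref{gain} with $\kappa=1/(8dn_d)$.

\textbf{Step 3.} Iterate Step 2 along compact intervals exhausting $I$. By \eqref{gain}, on each compact interval the stresses tend to zero geometrically in $C_tL^1_x$, and $\J/\sqrt\vr$ converges in $C_tL^2_x$. The limit $U'$ solves \eqref{QE} on $I$, and its energy is $E_0$ at every time.

We can arrange that $\|U'(t)-U(t)\|_*$ is at most $\varepsilon$ and tends to zero at the finite endpoints. Then $U'$ extends continuously to $\overline I$ with the required values. Finally, $U'$ can be taken arbitrarily close to $\hat U$ but differs from it, because $\E(\hat U)<E_0$. So there are infinitely many solutions.
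\end{proof}

\subsection{Proof of Theorem \ref{main} in case (a)}

Choose $\varepsilon>0$ with $(2+2|c_\gamma|)\varepsilon\le E_0-\E(U_0)$, and put $t_0=0$. Suppose that at time $t_k$ we have reached a state of energy $e_k\le\E(U_0)$. Start a subsolution $\U$ from it by Lemma \ref{diss}, and take $b=\varepsilon(t-t_k)_+^2/(dm)$. Then $E[\Hb_b\U]\le e_k+\varepsilon$. Let
\[
t_{k+1}=\inf\{t\ge t_k:\ \E(U^b(t))\le e_k-\varepsilon\}.
\]
By lower semicontinuity $t_{k+1}>t_k$, and the infimum is attained if it is finite. In that case we continue from $U^b(t_{k+1})$. The energy drops by at least $\varepsilon$ at each step, so $t_{k+1}=\infty$ after finitely many steps.

On $(t_k,t_{k+1})$ the subsolution $\Hb_b\U$ is regular and $\Pi\le E-\E\le2\varepsilon$. Hence $\widetilde E\le e_k+\varepsilon+2|c_\gamma|\varepsilon\le E_0-\varepsilon$. Apply Proposition \ref{CI} on each of these intervals and concatenate. \qed

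\subsection{Proof of Theorem \ref{dense} and of case (b)}\label{sb}

Define the \emph{gap} of a state by $G(U)=E_0-\E(U)$. Let $\B$ be the given dissipative solution, with state $B$. If $G(B(t))=0$ for all $t$, then $B$ is already the required weak solution. Otherwise let
\begin{equation}\label{tstar}
t_*=\inf\{t\ge0:\ G(B(t))>0\}.
\end{equation}
Before $t_*$, $B$ is a weak solution of energy $E_0$. Choose $\tau_n\ge t_*$ with $\tau_n\to t_*$ and $G(B(\tau_n))>0$. Let $\V^n$ be $\B$ restarted at $\tau_n$. For $0<\theta<1$, the subsolution
\[
\U=(1-\theta)\B+\theta\sum_{n\ge1}2^{-n}\V^n
\]
agrees with $\B$ up to $t_*$. Since $c_\gamma\le0$,
\[
\widetilde E[\U]\le E[\U]\le E_0-\theta\sum_{\tau_n<t}2^{-n}G(B(\tau_n)).
\]
The last sum is positive for every $t>t_*$. Lemma \ref{smooth} and Proposition \ref{CI} on $(t_*,\infty)$ give infinitely many weak continuations of $B|_{[0,t_*]}$, with energy $E_0$ for all $t>t_*$. They are as close to $B$ on $[0,T]$ as we wish, provided that $\theta$, $\sum\sigma_j$ and the tolerance in Proposition \ref{CI} are small.

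So if there are only finitely many weak solutions, every dissipative solution has zero gap at all times. This applies to the midpoint of any two of them. Strict convexity of $P$ then shows that their densities agree, and strict convexity in $\J$ shows that their momenta agree. This proves Theorem \ref{dense}. Case (b) follows by Lemma \ref{diss}. \qed

\subsection{Proof of Theorem \ref{main} in case (c)}\label{sc}

We take all subsolutions given by Lemma \ref{diss}, including restarts, to be pressure exact. Let $\B$ be one with datum $U_0$, and denote its density by $r$. If its gap vanishes identically, we are done. Otherwise define $t_*$ by \eqref{tstar}. If $G(B(t_*))>0$, we continue from $t_*$ by case (a). After a shift of time, we may therefore assume that
\begin{equation}\label{setting}
\E(B(0))=E_0,\qquad G(B(\tau_n))>0\ \text{ for some }\tau_n\downarrow0 .
\end{equation}

We measure the pressure defect relative to $\B$ by
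\[
\Pi_B[\U]=\int_\Omega\Big(\frac q{\gamma-1}-P(r)-P'(r)(\vr-r)\Big).
\]
This functional is affine in $\U$, vanishes at $\B$, and dominates $\Pi[\U]$.

\begin{proposition}\label{key}
There is $T>0$ with the following property. For every $t_0\in(0,T)$ with $G(B(t_0))>0$, there are $\mu>0$ and a subsolution $\V$ on $[0,T]$, equal to $\B$ on $[0,t_0]$, such that
\[
E[\V]+|c_\gamma|\,\Pi_B[\V]\le E_0-\mu\qquad\text{a.e. in }(t_0,T).
\]
\end{proposition}

We first deduce case (c). We may assume $\tau_n<T$ for all $n$. Let $\V^n,\mu_n$ correspond to $t_0=\tau_n$, and put $\U=\sum_{n\ge1}2^{-n}\V^n$. Since $E$ and $\Pi_B$ are affine,
\[
\widetilde E[\U]\le E[\U]+|c_\gamma|\Pi_B[\U]\le E_0-\sum_{\tau_n<t}2^{-n}\mu_n .
\]
The densities of $\U$ are precompact in $L^\gamma$, because their square roots are bounded in $H^1$. Lemma \ref{smooth} and Proposition \ref{CI} give a weak solution on $[0,T]$ starting from $B(0)$, with energy $E_0$ on $[0,T)$. Its state at time $T$ is $U^b(T)$, whose energy is less than $E_0$ by \eqref{real} and lower semicontinuity. Case (a) continues it for all time. \qed

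\begin{proof}[Proof of Proposition \ref{key}]
We restart $\B$ at $t_0$, average the result with $\B$, and smooth it. Whenever this opens a large gap we restart again. As long as it does not, the densities turn out to be regular and close to each other, and this makes the pressure defect small.

Let $T\le1$. Below, $C$ depends only on $d,\Omega,a,\gamma,\hbar,m,E_0$. In particular it is independent of $t_0$, $T$ and the number of steps.

\textbf{Step 1: construction.} Put $\nu=1/(16dm)$ and $S_0=G(B(t_0))$, and let $\V_0$ be $\B$ restarted at $t_0$. Given $t_0\le\dots\le t_k$, $S_0,\dots,S_k$ and $\V_k$, define
\[
b_k(t)=\frac\nu2\sum_{j\le k}16^{j-k}S_j(t-t_j)_+^2,\qquad \W_k=\Hb_{b_k}\frac{\B+\V_k}2 .
\]
Write $V_k,W_k$ for the states of $\V_k,\W_k$. The set of $t\in[t_k,T]$ with $G(W_k(t))\ge256S_k$ is closed. If it is not empty, let $t_{k+1}$ be its minimum, put $S_{k+1}=G(W_k(t_{k+1}))$, and let $\V_{k+1}$ be $\W_k$ restarted at $t_{k+1}$. We allow $t_{k+1}=t_k$.

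Since $256S_k\le S_{k+1}\le E_0$, the set is empty for some first index $k=n$. We then put $t_{n+1}=T$ and $\V=\V_{n+1}=\W_n$. All these subsolutions equal $\B$ on $[0,t_0]$. On $(t_k,T)$, $\V_k$ is pressure exact and $E[\V_k]\le E_0-S_k$.

\textbf{Step 2: energy.} On $(t_j,t_{j+1})$ and for $j\le i\le n$, we have
\begin{equation}\label{rec}
\V_{i+1}=\Hb_{b_i}\frac{\B+\V_i}2,\qquad b_i=16^{j-i}b_j,\qquad \frac{dm}2b_i''\le\frac{16^{j-i}}{16}S_j .
\end{equation}
By \eqref{avgE}, the numbers $z_i=2^{i-j}(E_0-E[\V_i])$ satisfy $z_j\ge S_j$ and $z_{i+1}\ge z_i-8^{j-i-1}S_j$. Therefore
\begin{equation}\label{slack}
E[\V_i]\le E_0-2^{j-i-1}S_j\quad\text{a.e. in }(t_j,t_{j+1}),\qquad j\le i\le n+1 .
\end{equation}
In particular, every $\V_i$ has energy bound $E_0$ on $[0,T]$.

\textbf{Step 3: consequences of the stopping rule.} Let $\vr^k$ be the density of $\V_k$, and let $t_k\le t<t_{k+1}$. Then $G(W_k)<256S_k$. Apply \eqref{avgI} to $(\B+\V_k)/2$. Apply it also to $\B$ and $\V_k$ separately, and use the convexity of $\E$. This gives
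\begin{equation}\label{stop}
G\Big(\frac{B+V_k}2\Big)\le257S_k,\qquad \Fi(f)-\Fi(e^{b_k\Delta}f)\le CS_k\quad\text{for }f=r,\ \vr^k .
\end{equation}

\textbf{Step 4: distance between the densities.} Put
\[
h(\vr,r)=\|\sqrt\vr-\sqrt r\|_2^2,\qquad h_k=h(\vr^k,r),\qquad y_k=\sqrt{b_kS_k}.
\]
On $[t_k,t_{k+1}]$ we have
\begin{equation}\label{bk}
\tfrac\nu2S_k(t-t_k)^2\le b_k(t)\le\nu T^2S_k .
\end{equation}
Hence $S_k(t-t_k)+b_k(t)\le Cy_k(t)$. Lemma \ref{hell} and \eqref{stop} give $h_k(t)\le2h_k(t_k)+Cy_k(t)$.

For $k<n$, the density $\vr^{k+1}(t_{k+1})$ equals $e^{b_k\Delta}(r+\vr^k)/2$. By the triangle inequality and \eqref{hprop},
\[
h_{k+1}(t_{k+1})\le h_k(t_{k+1})+Cb_k(t_{k+1})\le2h_k(t_k)+Cy_k(t_{k+1}).
\]
On the other hand $b_{k+1}(t_{k+1})=b_k(t_{k+1})/16$, so
\[
y_{k+1}(t_{k+1})\ge4y_k(t_{k+1})\ge4y_k(t_k).
\]
Starting from $h_0(t_0)=0$, induction yields $h_k(t_k)\le\frac C2y_k(t_k)$, with $C$ the constant in the recursion. Consequently
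\begin{equation}\label{hk}
h_k(t)\le C\sqrt{b_k(t)S_k}\qquad(t_k\le t\le t_{k+1}).
\end{equation}

\textbf{Step 5: pressure defect.} Let $\delta>0$, and take $T_\delta,C_\delta$ from Lemma \ref{sup}. Require $T\le T_\delta$ and $\nu E_0T^2\le T_\delta$. Fix $t\in(t_j,t_{j+1})$. By \eqref{stop} and Lemma \ref{sup}, both $f=r$ and $f=\vr^j$ satisfy
\[
\|e^{s\Delta}f\|_\infty^{\gamma-1}\le N(s):=C_\delta+C\delta\sqrt{S_j/\min\{s,b_j\}}\qquad(s>0).
\]
Put $\beta_i=b_i+\dots+b_n$. Iterating \eqref{rec} gives, on $(t_j,t_{j+1})$,
\begin{equation}\label{expand}
\V=2^{j-n-1}\Hb_{\beta_j}\V_j+\sum_{i=j}^n2^{i-n-1}\Hb_{\beta_i}\B,\qquad
16^{j-i}b_j\le\beta_i\le2\cdot16^{j-i}b_j .
\end{equation}
The weights in this formula sum to one. With $\eta=C_\delta T+\delta$, estimates \eqref{bk} and \eqref{hk} give
\[
\int_0^{\beta_i}N(s)\,ds\le C\,4^{j-i}\eta S_j,\qquad N(\beta_j)\,h_j\le C\eta S_j .
\]
Both $\B$ and $\V_j$ are pressure exact on this interval. Lemma \ref{press} therefore yields
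\[
\Pi_B[\Hb_{\beta_j}\V_j]\le C\eta S_j,\qquad \Pi_B[\Hb_{\beta_i}\B]\le C\,4^{j-i}\eta S_j .
\]
Summing in \eqref{expand}, we obtain $\Pi_B[\V]\le C\eta\,2^{j-n-1}S_j$.

Choose first $\delta$ and then $T$ so small that $|c_\gamma|C\eta\le1/4$. These choices do not depend on $t_0$. With \eqref{slack} for $i=n+1$, we get
\[
E[\V]+|c_\gamma|\Pi_B[\V]\le E_0-2^{j-n-3}S_j\le E_0-2^{-n-3}S_0
\]
a.e.\ on each $(t_j,t_{j+1})$. This proves the proposition.
\end{proof}

\subsection{Proof of Corollary \ref{box}}

Extend the data by reflection in the faces of $Q$, as a scalar and a vector field, to the torus with periods $2L_i$. This multiplies the energy by $2^d$. The Galerkin solutions of Lemma \ref{diss} are invariant under the reflections, by uniqueness. Restarts, convex combinations, $\Hb_b$ and Step 1 of Proposition \ref{CI} preserve invariance.

In Step 2 of that proposition, take cutoffs supported in $K'\times Q$ with $\sum\chi_j^2=1$ on $K\times Q'$. Here $Q'\Subset Q$ is chosen to carry at least half of $\int_Q\tr\R$ for every $t\in K$. Extend $\w$ and $\mathbb V$ by reflection. Then $\mathbb A$ is invariant, and \eqref{gain} holds with $\kappa/2$. We thus obtain an invariant weak solution on the torus.

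The test functions in the statement extend to invariant Lipschitz functions. The extension of $\varphi$ has Lipschitz divergence, since $\dv\varphi$ extends evenly. Such functions are admissible on the torus, by mollification and dominated convergence. Dividing the resulting identities by $2^d$ gives the claim. \qed

\appendix
\section{Appendix}

Throughout we assume hypothesis (c) and \eqref{setting}, and $C$ is as in Section \ref{sc}. All densities belong to states of mass $m$ and energy at most $E_0$. The letter $r$ now denotes any such density.

\subsection{The Hellinger distance}

The function $h$ is jointly convex, and $\sqrt h$ is a metric. By convexity and the estimate $\|f(\cdot-X)-f\|_2\le\|X\cdot\nabla f\|_2$,
\begin{equation}\label{hprop}
h\Big(\frac{\vr+r}2,r\Big)\le\frac12h(\vr,r),\qquad h(\vr_s,r_s)\le h(\vr,r),\qquad h(\vr_s,\vr)\le Cs .
\end{equation}

\begin{lemma}\label{hell}
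If $U=[\vr,\J]$ and $U'=[r,\J']$ are the states of dissipative solutions with energy bound $E_0$, then for $t\ge\tau$
\[
h(\vr,r)(t)\le2h(\vr,r)(\tau)+C\int_\tau^tG\Big(\frac{U+U'}2\Big).
\]
\end{lemma}

\begin{proof}
The quantity $H=\int(\vr-r)^2/(\vr+r)$ lies between $h$ and $2h$. Suppose first that the fields are smooth in $x$ and the densities are positive. Put $\mathbf A=r\J-\vr\J'$ and $\mathbf D=r\nabla\vr-\vr\nabla r$. The continuity equations give
\[
\frac{dH}{dt}=8\int_\Omega\frac{\mathbf A\cdot\mathbf D}{(\vr+r)^3}.
\]
A direct computation and the convexity of $P$ give
\[
\int_\Omega\frac{|\mathbf A|^2+\frac\hbar4|\mathbf D|^2}{2\vr r(\vr+r)}\le\E(U)+\E(U')-2\E\Big(\frac{U+U'}2\Big)\le2G\Big(\frac{U+U'}2\Big).
\]
Since $4\vr r\le(\vr+r)^2$, we get $dH/dt\le CG((U+U')/2)$.

In general, apply this to $U_s$ and $U'_s$, which solve the continuity equation and have energy at most $E_0$. Then let $s\to0$. The energy of their midpoint converges boundedly to that of $(U+U')/2$, by Jensen's inequality and lower semicontinuity.
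\end{proof}

\subsection{An upper bound for the density}

\begin{lemma}\label{sup}
For every $\delta>0$ there are $T_\delta,C_\delta>0$, depending also on $B(0)$, with the following property. Let $\vr$ be the density at a time $t\le T_\delta$ of a dissipative solution with datum $B(0)$ and energy bound $E_0$. If $0<\beta\le T_\delta$ and $\Fi(\vr)-\Fi(\vr_\beta)\le\Lambda$, then
\[
\|\vr_s\|_\infty^{\gamma-1}\le C_\delta+\delta\sqrt{\Lambda/\min\{s,\beta\}}\qquad(s>0).
\]
\end{lemma}

\begin{proof}
Put $w=\sqrt{\vr_\sigma}$, the square root of the heat flow at time $\sigma>0$, and $v=\log w$. The classical identity for the Fisher information reads
\[
-\frac d{d\sigma}\Fi(\vr_\sigma)=2\int_\Omega\vr_\sigma|\nabla^2\log\vr_\sigma|^2=8\|w\nabla^2v\|_2^2 .
\]
The right side controls $\|\nabla^2w\|_2^2$, as in \cite{Jun}. Indeed, $\nabla^2w=w\nabla^2v+w\nabla v\otimes\nabla v$, and
\[
\int_\Omega w^2|\nabla v|^4=-\frac12\int_\Omega w^2\dv(|\nabla v|^2\nabla v)\le C\|w\nabla^2v\|_2\,\big\|w|\nabla v|^2\big\|_2 .
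\]
Hence some $\sigma<\min\{s,\beta\}$ satisfies $\|\nabla^2w\|_2^2\le C\Lambda/\min\{s,\beta\}$. By the maximum principle, $\|\vr_s\|_\infty\le\|w\|_\infty^2$. It therefore suffices to prove, for every $\delta$, that
\begin{equation}\label{agmon}
\|w\|_\infty^{2(\gamma-1)}\le C_\delta+\delta\|\nabla^2w\|_2 .
\end{equation}

If $d=2$, use $\|w\|_\infty\le C_\vartheta\|w\|_{H^1}^{1-\vartheta}\|w\|_{H^2}^\vartheta$ with $0<\vartheta<1$ and $2\vartheta(\gamma-1)<1$, and then Young's inequality.

Let $d=3$ and $\gamma\le2$, and let $w_*$ be the square root of the density of $B(0)$. We claim that $w\to w_*$ in $H^1$ as $t,\sigma\to0$, uniformly over the solutions considered. By \eqref{L} and the energy bound, $e^{\sigma\Delta}U(t)\to B(0)$ in distributions, uniformly over these solutions. These states have energy at most $E_0=\E(B(0))$. Each of the three terms of $\E$ is lower semicontinuous, so each converges along any such sequence. Thus $w\to w_*$ weakly in $H^1$ with convergence of the norms, which proves the claim.

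Given $\epsilon>0$, we can therefore choose a smooth $\tilde w$ and $T_\delta$ such that $\|w-\tilde w\|_{H^1}\le\epsilon$ for $t,\sigma\le T_\delta$. Agmon's inequality gives
\[
\|w\|_\infty^2\le2\|\tilde w\|_\infty^2+C\epsilon\big(\|w\|_{H^2}+\|\tilde w\|_{H^2}\big).
\]
Since $2(\gamma-1)\le2$, this proves \eqref{agmon} for small $\epsilon$.
\end{proof}

\subsection{The relative pressure}

\begin{lemma}\label{press}
If $\|\vr_s\|_\infty^{\gamma-1}\le N(s)$ and $\|r_s\|_\infty^{\gamma-1}\le N(s)$ for $0<s\le\beta$, then
\[
\int_\Omega\big(P(\vr)-P(r)-P'(r)(\vr_\beta-r)\big)\le C\int_0^\beta N(s)\,ds+CN(\beta)\,h(\vr,r).
\]
\end{lemma}

\begin{proof}
Write $P(y|z)=P(y)-P(z)-P'(z)(y-z)$. By homogeneity, $P(y|z)$ is comparable to $|y^{\gamma/2}-z^{\gamma/2}|^2$ for $y,z\ge0$. For $f=\vr$ or $f=r$,
\[
L(f):=\int_\Omega\big(P(f)-P(f_\beta)\big)=a\gamma\int_0^\beta\!\!\int_\Omega f_s^{\gamma-1}\frac{|\nabla f_s|^2}{f_s}\,ds\le C\int_0^\beta N(s)\,ds .
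\]
The left side in the statement equals $L(\vr)+\int P(\vr_\beta|r)$. It is therefore at most
\[
L(\vr)+C\big\|(\vr_\beta)^{\gamma/2}-(r_\beta)^{\gamma/2}\big\|_2^2+C\big\|(r_\beta)^{\gamma/2}-r^{\gamma/2}\big\|_2^2 .
\]
The second term is at most $CN(\beta)h(\vr,r)$, by the mean value theorem and \eqref{hprop}.

For the third, let $g=r^{\gamma/2}$ and let $X$ be centred Gaussian with covariance $2\beta\I$. Then
\begin{align*}
CL(r)=C\Big\langle\int_\Omega P\big(r(\cdot-X)\,|\,r_\beta\big)\Big\rangle
&\ge\big\langle\|g(\cdot-X)-(r_\beta)^{\gamma/2}\|_2^2\big\rangle\\
&=\|g\|_2^2-\|g_\beta\|_2^2+\|g_\beta-(r_\beta)^{\gamma/2}\|_2^2 .
\end{align*}
Plancherel's identity gives $\|g-g_\beta\|_2^2\le\|g\|_2^2-\|g_\beta\|_2^2$. Hence the third term is at most $CL(r)$.
\end{proof}

\end{document}
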